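\documentclass{article}

\usepackage{amsmath, amssymb, amsthm, hyperref}
\usepackage[text={6in,8.5in}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\Spinc}{\mathrm{Spin}^c}
\newcommand{\TQ}{\Theta^3_{\Q}}
\newcommand{\TZ}{\Theta^3_{\Z}}
\newcommand{\Ctop}{\mathcal{C}^{\mathrm{top}}}
\DeclareMathOperator{\lk}{lk}

\title{Rational homology cobordism and periodicity of correction terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct integer-valued homomorphisms on the rational homology cobordism group from the Heegaard Floer correction terms. They show that this group has a $\Z^\infty$ summand, and that it is not generated by surgeries on knots, or on links with any fixed number of components. The construction also applies to Casson--Gordon invariants, and gives a $\Z^\infty$ summand of the topological concordance group consisting of algebraically slice knots.
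\end{abstract}

\section{Introduction}\label{sec:introduction}

Let $Y_1$ and $Y_2$ be oriented rational homology 3-spheres. Recall that they are \textit{rational homology cobordant} if $Y_1\#-Y_2$ bounds a smooth rational homology ball. The equivalence classes form an abelian group $\TQ$ under connected sum, and the same definition over the integers gives the group $\TZ$. Write $\Z^\infty$ for a free abelian group of countably infinite rank. Both groups are known to contain $\Z^\infty$ as a subgroup. A subgroup need not split off, however, since its elements might be highly divisible. We will be concerned with two basic questions about the structure of $\TQ$ (see \cite{Hom, Savk} for surveys of these problems and their integral versions).

\begin{question}\label{q:main}
Does $\TQ$ have a $\Z^\infty$ summand? Is $\TQ$ generated by Dehn surgeries on knots in $S^3$?
\end{question}

For $\TZ$, the first question was answered by Dai, Hom, Stoffregen and Truong \cite{DHST}. Their homomorphisms use the spin structure of a homology sphere, which need not extend over a rational homology cobordism. For example, $\Sigma(2,3,7)$ has Rokhlin invariant one and bounds a rational homology ball \cite{FS}. As far as we know, no non-zero homomorphism $\TQ\to\Z$ has been constructed before.

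The best understood part of $\TQ$ is the subgroup generated by lens spaces. Lisca determined all of its relations \cite{Lisca}, and Aceto, Celoria and Park found a canonical minimal representative of each of its classes \cite{ACP}. In the direction of the second question, Kim and Livingston proved that $\TQ$ is not generated by manifolds whose first homology has prime power order \cite{KL}. Daemi, Liu and Miller Eismeier recently proved that there are integer homology spheres of arbitrarily large surgery number \cite{DLM}. That result concerns surgery on a single link, whereas Question~\ref{q:main} allows connected sums of any length.

Ozsv\'ath and Szab\'o \cite{OS03} assign a rational number $d(Y,\s)$, the \textit{correction term}, to each Spin$^c$ structure on a rational homology sphere. The K\"unneth formula gives
\begin{equation}\label{eq:kunneth}
d(Y_1\#Y_2,\s_1\#\s_2)=d(Y_1,\s_1)+d(Y_2,\s_2).
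\end{equation}
If $Y$ bounds a rational homology ball, then $d$ vanishes on a large set of Spin$^c$ structures, but one does not know in advance which set. This is why the resulting obstructions \cite{OwS, JN, GRS} have produced independence results and not homomorphisms on $\TQ$.

Our approach has a parallel in an idea of Hom, Lidman and Zufelt \cite{HLZ}. They observed that, by the K\"unneth formula, a lens space summand makes Heegaard Floer homology periodic as a function of the Spin$^c$ structure. They then obstructed reducible surgeries by ruling out this periodicity. We observe that when a connected sum bounds a rational homology ball, \eqref{eq:kunneth} similarly imposes a periodicity on the correction terms of each partial sum (Lemma~\ref{lem:periodic}). We will divide out all periods and split what remains into indecomposable pieces. The main step is to show that these pieces can only cancel in pairs (Theorem~\ref{thm:cancel}), so that counting them gives homomorphisms.

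To illustrate the method, we first recover a well-known fact.

\begin{proposition}\label{prop:squarefree}
Suppose that $Y_1$ and $Y_2$ are rational homology cobordant and that both have first homology of square-free order. Then there is an affine bijection $\Spinc(Y_1)\to\Spinc(Y_2)$ which preserves correction terms.
\end{proposition}

Our main results answer both parts of Question~\ref{q:main}.

\begin{theorem}\label{thm:summand}
The lens spaces $L(p,1)$, for primes $p\equiv 3\pmod 4$, form a basis of a $\Z^\infty$ summand of $\TQ$.
\end{theorem}

\begin{theorem}\label{thm:generation}
For $n\geq 1$, let $\mathcal{F}_n\subset\TQ$ be the subgroup generated by all $Y$ such that $H_1(Y)$ can be generated by $n$ elements. Then $\TQ/\mathcal{F}_n$ has a $\Z^\infty$ summand with a basis of Seifert fibered spaces.
\end{theorem}

\begin{corollary}\label{cor:surgeries}
For each $n$ there is a Seifert fibered rational homology sphere, no non-zero multiple of which is rational homology cobordant to a connected sum of Dehn surgeries on links with at most $n$ components. In particular, surgeries on knots do not generate $\TQ$.
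\end{corollary}
\begin{proof}
The first homology of a surgery on a link in $S^3$ is generated by the meridians, so every such connected sum lies in $\mathcal{F}_n$. Take any basis element from Theorem~\ref{thm:generation}.
\end{proof}

Our homomorphisms vanish on integer homology spheres. They therefore say nothing about whether surgeries on knots generate $\TZ$, but the vanishing is useful for knots. Let $\mathcal{T}$ be the smooth concordance group of topologically slice knots, and let $\mathcal{T}_\Delta$ be the subgroup generated by knots with Alexander polynomial one. Hedden, Livingston and Ruberman showed that $\mathcal{T}/\mathcal{T}_\Delta$ has infinite rank \cite{HLR}.

\begin{corollary}\label{cor:topslice}
The group $\mathcal{T}/\mathcal{T}_\Delta$ has a $\Z^\infty$ summand.
\end{corollary}

The cancellation theorem uses only formal properties of the correction terms, and Casson--Gordon invariants have these properties too. Let $\Ctop$ be the topological (locally flat) concordance group. Its subgroup of algebraically slice knots is non-trivial \cite{CG} and has infinite rank \cite{Jiang}. Livingston split an infinite cyclic summand off the smooth version of this subgroup \cite{Liv}, using an invariant which is not available topologically. We know of no earlier homomorphism $\Ctop\to\Z$ which is non-zero on an algebraically slice knot.

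\begin{theorem}\label{thm:top}
\begin{enumerate}
\item The algebraically slice twist knots of determinant $p^2$, for primes $p\geq 7$ with $p\equiv 3\pmod 4$, form a basis of a $\Z^\infty$ summand of $\Ctop$. Hence the subgroup of algebraically slice knots has a $\Z^\infty$ summand.
\item For each $n\geq1$, the quotient of $\Ctop$ by the subgroup generated by knots of unknotting number at most $n$ has a $\Z^\infty$ summand with a basis of algebraically slice knots.
\end{enumerate}
\end{theorem}

\section{Correction term preliminaries}\label{sec:review}

Homology and cohomology are taken with integer coefficients. An \textit{affine space} over a finite abelian group $H$ is a set $S$ with a free, transitive action of $H$. For a function $F$ from $S$ to an abelian group and $a\in H$, write
\[
D_aF(s)=F(s+a)-F(s).
\]

\subsection{Review of the correction terms}

For a rational homology sphere $Y$, the set $\Spinc(Y)$ is an affine space over $H^2(Y)\cong H_1(Y)$. The correction terms are invariant under conjugation of Spin$^c$ structures and change sign with the orientation of $Y$. Besides these facts and \eqref{eq:kunneth}, we need the following.

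\begin{theorem}[Ozsv\'ath--Szab\'o {\cite[Theorem 1.2]{OS03}}]\label{thm:d}
If $(Y,\s)$ bounds a Spin$^c$ 4-manifold $(X,\mathfrak{t})$, then
\begin{equation}\label{eq:mod2}
d(Y,\s)\equiv \frac{c_1(\mathfrak{t})^2-\sigma(X)}{4}\pmod 2.
\end{equation}
If $X$ is a rational homology ball, then $d(Y,\s)=0$.
\end{theorem}

When $X$ is a rational homology ball, the Spin$^c$ structures on $Y$ which extend over $X$ form a coset of the image $M$ of $H^2(X)\to H^2(Y)$, and $|M|^2=|H^2(Y)|$ (see \cite{CG, OwS}).

Next let $X$ be a 2-handlebody with boundary $Y$ and intersection matrix $Q$. Spin$^c$ structures on $Y$ are represented by characteristic covectors $c$, and $a\in H^2(Y)$ acts by $c\mapsto c+2a$. Thus \eqref{eq:mod2} gives
\begin{equation}\label{eq:linking}
D_aD_b\big(\tfrac12 d\big)\equiv a^TQ^{-1}b\pmod \Z.
\end{equation}
The right-hand side is the linking form of $Y$, up to sign. In particular it is non-singular.

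\subsection{Properties of profiles}

We now isolate this structure. A \textit{profile} $A=(S,F)$ consists of an affine space $S$ over a finite abelian group $H$ and a function
\[
F=(f,q):S\to\R\times\Q/\Z
\]
such that $\lambda(a,b)=D_aD_bq(s)$ does not depend on $s$ and is a non-singular pairing on $H$. This pairing is automatically symmetric and bilinear, and
\begin{equation}\label{eq:affine}
D_aq(s+b)=D_aq(s)+\lambda(a,b).
\end{equation}
Orthogonal complements are taken with respect to $\lambda$. We freely use the identities $|I||I^\perp|=|H|$, $I^{\perp\perp}=I$ and $(I\cap J)^\perp=I^\perp+J^\perp$ for subgroups $I,J\subset H$.

An \textit{isomorphism} of profiles is an affine bijection which preserves $F$ up to an additive constant. A profile is \textit{trivial} if $H=0$. The \textit{negative} of $A$ is $-A=(S,-F)$, and the \textit{sum} $A'\oplus A''$ is $S'\times S''$ with the function $F'+F''$.

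We call $A$ \textit{null} if $F$ is constant on a coset $s+M$ with $|M|^2=|H|$. In that case $\lambda$ vanishes on $M$, so $M=M^\perp$. For example, $A\oplus -A$ is null by way of the diagonal.

To a rational homology sphere we assign
\[
A(Y)=\big(\Spinc(Y),\,(d,\ \tfrac12d \bmod \Z)\big).
\]
This is a profile by \eqref{eq:linking}. It takes connected sums to sums, and it is null if $Y$ bounds a rational homology ball.

A subgroup $I\subset H$ is a \textit{period} of $A$ at $s\in S$ if $I\subset I^\perp$ and
\[
F(x+a)=F(x)\qquad\text{for all } x\in s+I^\perp \text{ and } a\in I.
\]
Then $F$ descends to $(s+I^\perp)/I$. The result is a profile over $I^\perp/I$, which we denote by $A/I$. We call $A$ \textit{reduced} if it has no non-zero period. The next lemma is a version of sublagrangian reduction in the Witt theory of linking forms.

\begin{lemma}\label{lem:reduction}
Let $I$ be a period of $A$, and let $B$ be any profile. Then $A\oplus B$ is null if and only if $(A/I)\oplus B$ is null.
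\end{lemma}
\begin{proof}
The subgroup $I$ is also a period of $A\oplus B$, with quotient $(A/I)\oplus B$. We may therefore assume that $B$ is trivial. Let $I$ be a period at $s$. If $A/I$ is null, then $F$ is constant on the preimage of a coset of size $|I^\perp/I|^{1/2}$. This preimage has size $|H|^{1/2}$, so $A$ is null.

Conversely, suppose that $F$ is constant on $t+M$, where $M=M^\perp$. For $a\in M\cap I$ we have $D_aq(t)=0=D_aq(s)$, and so $\lambda(a,t-s)=0$ by \eqref{eq:affine}. Thus $t-s\in(M\cap I)^\perp=M+I^\perp$. After moving $t$ within $t+M$, we may assume $t\in s+I^\perp$. Then $F$ is constant on $t+M'$, where $M'=(M\cap I^\perp)+I$. Since $I\subset I^\perp$, we have
\[
(M')^\perp=(M+I)\cap I^\perp=(M\cap I^\perp)+I=M'.
\]
Hence $|M'/I|^2=|I^\perp/I|$, and $A/I$ is null.
\end{proof}

\subsection{Periodicity and a proof of Proposition \ref{prop:squarefree}}

The following is our counterpart of the periodicity lemma in \cite{HLZ}.

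\begin{lemma}\label{lem:periodic}
Suppose that $A'\oplus A''$ is null, with $F'+F''$ constant on $(s',s'')+M$ and $M=M^\perp$. Then $I=M\cap H'$ is a period of $A'$ at $s'$, and the projection of $M$ to $H'$ is $I^\perp$.
\end{lemma}
\begin{proof}
An element $a\in H'$ is orthogonal to the projection of $M$ if and only if $(a,0)\in M^\perp=M$. So the projection is $I^\perp$, and in particular $I\subset I^\perp$. Given $x\in s'+I^\perp$, choose $y$ so that $(x,y)$ lies in $(s',s'')+M$. For $a\in I$, the point $(x+a,y)$ lies in the same coset. Therefore $F'(x+a)+F''(y)=F'(x)+F''(y)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:squarefree}]
The function $d(Y_1,\cdot)-d(Y_2,\cdot)$ vanishes on a coset of some $M=M^\perp$ in $H^2(Y_1)\oplus H^2(Y_2)$. If $I\subset I^\perp$ in a group $H$, then $|I|^2$ divides $|H|$. Hence $A(Y_1)$ and $A(-Y_2)$ are reduced. By Lemma~\ref{lem:periodic}, $M$ meets each summand trivially and projects onto each. The coset is therefore the graph of the required bijection.
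\end{proof}

\section{Prime profiles}\label{sec:prime}

In this section we construct the homomorphisms and prove the results about $\TQ$. A profile is \textit{prime} if it is non-trivial, reduced, and not isomorphic to a sum of two non-trivial profiles.

\subsection{Cancellation and multiplicities}

Arguments which force a metabolizer to be the graph of an isometry have been used for particular families of knots; see for instance \cite{CKP}. Averaging over a metabolizer is also familiar from the study of concordance orders \cite{LN, GRS}. The following theorem combines the two, with no hypothesis on the groups involved.

\begin{theorem}\label{thm:cancel}
Let $P_1,\dots,P_k$ be prime profiles, and write $F_i=(f_i,q_i)$ for the function of $P_i$. If $P_1\oplus\cdots\oplus P_k$ is null and $f_1$ is not constant, then $P_1\cong -P_j$ for some $j\neq 1$.
\end{theorem}
\begin{proof}
Suppose that $\sum F_i$ is constant on $s+M$, where $M=M^\perp$. Use the coordinates of $s$ as base points to regard each $F_i$ as a function on its group $H_i$. Since $P_i$ is reduced, Lemma~\ref{lem:periodic} shows that
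\begin{equation}\label{eq:onto}
M\cap H_i=0\qquad\text{and}\qquad M\to H_i \text{ is onto}.
\end{equation}

We first claim that $M\cap(H_1\oplus H_j)\neq 0$ for some $j\neq 1$. If not, then Lemma~\ref{lem:periodic}, applied to $A'=P_1\oplus P_j$, shows that $M\to H_1\oplus H_j$ is onto for every $j\neq1$. Choose $(x_1,\dots,x_k)\in M$ uniformly at random, and set $X_i=f_i(x_i)$. The pair $(x_1,x_j)$ is uniformly distributed on $H_1\oplus H_j$, so $X_1$ and $X_j$ are independent. As $\sum X_i$ is constant,
\[
\mathrm{Var}(X_1)=-\sum_{j\neq 1}\mathrm{Cov}(X_1,X_j)=0.
\]
By \eqref{eq:onto}, $f_1$ is then constant. This contradiction proves the claim.

Fix $j\neq1$ with $I=M\cap(H_1\oplus H_j)\neq 0$. By Lemma~\ref{lem:periodic}, $I$ is a period of $P_1\oplus P_j$ at $0$, and the projection of $M$ to $H_1\oplus H_j$ is $I^\perp$. Let $G\subset H_1$ be the projection of $I$. It is non-zero because $I\cap H_j=0$. We will show that $G=H_1$.

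Let $a\in G$, $b\in G^\perp$ and $x\in H_1$. Choose $a'\in H_j$ with $(a,a')\in I$. By \eqref{eq:onto}, we can also choose $x'\in H_j$ with $(x,x')\in I^\perp$. Since $(b,0)\in I^\perp$, we have $(x+b,x')\in I^\perp$ as well. Periodicity at these two points gives
\[
D_aF_1(x)=-D_{a'}F_j(x')=D_aF_1(x+b).
\]
Thus
\begin{equation}\label{eq:mixed}
D_aD_bF_1=0 \text{ on } H_1\qquad\text{for all } a\in G \text{ and } b\in G^\perp.
\end{equation}

Next we show that $G_0=G\cap G^\perp$ is a period of $P_1$. Certainly $G_0\subset G_0^\perp$. For $a\in G_0$, equation \eqref{eq:mixed} says that $D_af_1$ is constant on each coset of $\langle a\rangle$. Its sum over such a coset is zero and it is real-valued, so $D_af_1=0$ everywhere. As for $q_1$, the map $a\mapsto D_aq_1(0)$ is a homomorphism $G_0\to\Q/\Z$, by \eqref{eq:affine} and the vanishing of $\lambda$ on $G_0$. By non-singularity it has the form $a\mapsto-\lambda(a,t)$ for some $t\in H_1$. Then \eqref{eq:affine} gives $D_aq_1=0$ on $t+G_0^\perp$ for all $a\in G_0$. So $G_0$ is a period at $t$, and since $P_1$ is reduced, $G_0=0$.

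It follows that $H_1=G\oplus G^\perp$ and that $\lambda$ is non-singular on both summands. By \eqref{eq:mixed},
\[
F_1(a+b)=F_1(a)+F_1(b)-F_1(0)\qquad\text{for } a\in G \text{ and } b\in G^\perp.
\]
Hence $P_1$ is isomorphic to a sum of profiles over $G$ and $G^\perp$. Since $P_1$ is prime, $G=H_1$.

The same argument shows that $I$ projects onto $H_j$. Together with \eqref{eq:onto}, this makes $I$ the graph of an isomorphism $H_1\to H_j$. Finally, $F_1+F_j$ is constant on $I$ because $I$ is a period at $0$. Therefore $P_1\cong -P_j$.
\end{proof}

Given a profile $A$, start from the list consisting of $A$ alone and apply the following moves as long as possible:
\begin{itemize}
\item replace a member by its quotient by a non-zero period;
\item replace a member by two non-trivial profiles whose sum is isomorphic to it;
\item delete a trivial member.
\end{itemize}
Each move replaces a member by at most two smaller ones, so the process stops. The result is a list $P_1,\dots,P_k$ of primes, which we call a \textit{factorization} of $A$. The group of each $P_i$ is a subquotient of the group of $A$. By Lemma~\ref{lem:reduction}, if $A$ is null then so is $P_1\oplus\cdots\oplus P_k$.

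Call a prime $P$ \textit{chiral} if its function $f$ is not constant and $P\not\cong -P$. For such a $P$, define the \textit{multiplicity}
\[
m_P(A)=\#\{i\mid P_i\cong P\}-\#\{i\mid P_i\cong -P\}.
\]

\begin{proposition}\label{prop:mult}
The integer $m_P(A)$ does not depend on the factorization. It is additive under sums and vanishes on null profiles. It also vanishes unless the group of $P$ is a subquotient of the group of $A$.
\end{proposition}
\begin{proof}
We show by induction on $k$ that the signed count is zero for any list of primes whose sum is null. This is clear if no member is isomorphic to $\pm P$. Otherwise, suppose $P_i\cong\pm P$. Theorem~\ref{thm:cancel} provides $j\neq i$ with $P_j\cong -P_i$. The profile $P_i\oplus P_j$ has a period with trivial quotient, namely the graph of this isomorphism. By Lemma~\ref{lem:reduction}, the sum of the other members is null. Removing $P_i$ and $P_j$ does not change the signed count, which completes the induction.

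Concatenating factorizations of $A$ and $B$ gives a factorization of $A\oplus B$, and negating a factorization of $A$ gives one of $-A$. Two factorizations of $A$ thus combine to a factorization of the null profile $A\oplus -A$, whose signed count is the difference of theirs. Hence $m_P(A)$ is well defined, and the remaining statements follow.
\end{proof}

We will produce summands in the standard way. Suppose that $g_1,g_2,\dots$ are elements of an abelian group $\Gamma$ and that $m_1,m_2,\dots:\Gamma\to\Z$ are homomorphisms satisfying
\begin{equation}\label{eq:dual}
m_i(g_j)=\delta_{ij},\qquad\text{and for each } g\in\Gamma \text{ only finitely many } m_i(g) \text{ are non-zero}.
\end{equation}
Then $g\mapsto\sum m_i(g)g_i$ is a retraction, so the $g_i$ form a basis of a $\Z^\infty$ summand of $\Gamma$. The same holds in any subgroup containing the $g_i$, and in its quotient by any subgroup on which all the $m_i$ vanish.

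\subsection{Examples and the proofs of Theorems \ref{thm:summand} and \ref{thm:generation}}

It remains to recognize chiral primes. Call a profile \textit{even} if $S=H$ has odd order and $F(-x)=F(x)$ for all $x$. If $|H_1(Y)|$ is odd, then $A(Y)$ is even, with the spin structure as origin.

\begin{lemma}\label{lem:criteria}
Let $A$ be a profile and let $p\equiv 3\pmod 4$ be a prime.
\begin{enumerate}
\item If $H\cong\Z/p$ and $f$ is not constant, then $A$ is a chiral prime.
\item If $A$ is even, $H\cong\Z/p^2$, and $f$ is not constant on $pH$, then $A$ is a chiral prime.
\item If $A$ is even and non-trivial, and $f$ attains its maximum or its minimum only at $0$, then $A$ is reduced and $A\not\cong -A$.
\end{enumerate}
\end{lemma}
\begin{proof}
We first observe that if $I$ is a period of an even profile, at $s$ say, then $f$ is constant on $I$. For $a\in I$, equation \eqref{eq:affine} gives
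\[
D_aq(0)+\lambda(a,s)=0=D_{-a}q(0)-\lambda(a,s).
\]
Since $q(a)=q(-a)$, we get $2\lambda(a,s)=0$, and so $\lambda(a,s)=0$ because $|H|$ is odd. Thus $0\in s+I^\perp$, and $f(a)=f(0)$ for all $a\in I$.

In (1), there is no non-zero subgroup with $I\subset I^\perp$. In (2), the only one is $pH$, which is not a period by the observation. In both cases $H$ is indecomposable, so $A$ is prime. An isomorphism $A\cong -A$ would induce an automorphism of $H$ taking $\lambda$ to $-\lambda$. This is impossible, as $-1$ is not a square modulo $p$.

In (3), $A$ is reduced by the observation. One extreme value of $f$ is attained exactly once. The other is attained at some $x\neq0$, and hence also at $-x\neq x$. An isomorphism $A\cong -A$ would exchange the maxima with the minima, so there is none.
\end{proof}

For a chiral prime $P$, write $m_P(Y)=m_P(A(Y))$. If $Y$ and $Y'$ are rational homology cobordant, then Proposition~\ref{prop:mult} gives $m_P(Y)=-m_P(-Y')=m_P(Y')$. So we have a homomorphism
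\[
m_P:\TQ\to\Z.
\]
Suppose that $Y_1,Y_2,\dots$ have first homology groups of distinct orders and that each $P_i=A(Y_i)$ is a chiral prime. Then the $Y_i$ and the $m_{P_i}$ satisfy \eqref{eq:dual}. Indeed, $m_{P_i}(Y)=0$ as soon as $|H_1(Y_i)|>|H_1(Y)|$.

\begin{proof}[Proof of Theorem \ref{thm:summand}]
The correction terms of $L(p,1)$ are not constant, by \eqref{eq:linking}. Hence $A(L(p,1))$ is a chiral prime by Lemma~\ref{lem:criteria}(1), and the preceding paragraph applies.
\end{proof}

For the next proof we need correction terms which do not split as a sum. Kim and Livingston \cite{KL} used a failure of splitting between different primary parts of $H_1$. Here we rule out every splitting, by adapting Eichler's argument on the decomposition of definite lattices.

\begin{proof}[Proof of Theorem \ref{thm:generation}]
Fix an even integer $k>n$. For odd $r\geq 3$, let $Y_r$ be the double branched cover of the alternating pretzel knot $P(r,\dots,r)$ with $k+1$ strands. This is a Seifert fibered space. One checkerboard graph of the standard diagram is a cycle of length $k+1$ in which each edge is repeated $r$ times. The corresponding Goeritz lattice is, up to sign, the root lattice $A_k$ with its form multiplied by $r$. Call this positive definite lattice $\Lambda$, and set $H=\Lambda^*/\Lambda\cong H_1(Y_r)$. The order $|H|=r^k(k+1)$ is odd. Every entry of the Gram matrix is divisible by $r$, so $H$ surjects onto $(\Z/r)^k$ and cannot be generated by $n$ elements.

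By \cite[Theorem 3.4]{OS05}, for one orientation of $Y_r$ the correction terms are the maxima of $(k-|c|^2)/4$ over the cosets of $2\Lambda$ in the set of characteristic covectors $c$ of $\Lambda$. Since $\Lambda$ is an even lattice, these covectors are the elements of $2\Lambda^*$. Thus we may identify $\Spinc(Y_r)$ with $H$ so that
\[
d(x)=\frac{k}{4}-\phi(x),\qquad\text{where}\qquad \phi(x)=\min\{|v|^2\mid v\in\Lambda^*,\ [v]=x\}.
\]
The pairing is $\lambda([v],[w])=-v\cdot w \bmod\Z$. The profile $A(Y_r)$ is even, and $d$ attains its maximum only at $0$. By Lemma~\ref{lem:criteria}(3), it is reduced and not isomorphic to its negative.

Suppose that $A(Y_r)$ is isomorphic to a sum. Then there is an orthogonal decomposition $H=H'\oplus H''$ with
\begin{equation}\label{eq:split}
\phi(x'+x'')=\phi(x')+\phi(x'')\qquad\text{for } x'\in H' \text{ and } x''\in H''.
\end{equation}
The lattice $\Lambda^*$ is $A_k^*$ with its form divided by $r$. It is therefore generated by vectors $w_0,\dots,w_k$ of minimal non-zero length, with
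\[
|w_i|^2=\frac{k}{r(k+1)},\qquad w_i\cdot w_j=-\frac{1}{r(k+1)}\quad (i\neq j).
\]
The classes $[w_i]$ are non-zero, and $\phi$ takes its least positive value on them. By \eqref{eq:split}, each $[w_i]$ lies in $H'$ or in $H''$. No two of them are orthogonal under $\lambda$, so they all lie in the same summand. Since they generate $H$, the other summand is zero.

Hence each $P_r=A(Y_r)$ is a chiral prime, and the $Y_r$ and $m_{P_r}$ satisfy \eqref{eq:dual}. If $H_1(Y)$ is generated by $n$ elements, then so is each of its subquotients, and $m_{P_r}(Y)=0$ by Proposition~\ref{prop:mult}. Thus every $m_{P_r}$ vanishes on $\mathcal{F}_n$.
\end{proof}

Write $\Sigma(K)$ for the double branched cover of a knot $K$. The assignment $K\mapsto\Sigma(K)$ is a homomorphism from the smooth concordance group to $\TQ$.

\begin{proof}[Proof of Corollary \ref{cor:topslice}]
For infinitely many primes $p\equiv3\pmod 4$, Hedden, Livingston and Ruberman \cite{HLR} construct a topologically slice knot $K_p$ with $H_1(\Sigma(K_p))\cong\Z/p^2$, whose correction terms are not constant on the subgroup of order $p$. Here the spin structure is the origin. By Lemma~\ref{lem:criteria}(2), $P_p=A(\Sigma(K_p))$ is a chiral prime. The knots $K_p$ and the homomorphisms $K\mapsto m_{P_p}(\Sigma(K))$ satisfy \eqref{eq:dual}. These homomorphisms vanish on $\mathcal{T}_\Delta$, since a knot with Alexander polynomial one has $H_1(\Sigma(K))=0$.
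\end{proof}

\section{Topological concordance}\label{sec:top}

Let $\lk$ denote the linking form on $H_1(\Sigma(K))$. For a character $\chi:H_1(\Sigma(K))\to\Q/\Z$ of prime power order, let $\sigma(K,\chi)\in\Q$ be the Casson--Gordon signature $\sigma_1\tau(K,\chi)$ of \cite{CG}. It satisfies $\sigma(K,0)=0$ and $\sigma(K,-\chi)=\sigma(K,\chi)$. We use three further properties.

\begin{enumerate}
\item[(i)] If $K$ is topologically slice, then there is a subgroup $M=M^\perp$ of $H_1(\Sigma(K))$ such that $\sigma(K,\lk(x,\cdot))=0$ for every $x\in M$ of prime power order \cite[Theorem 2]{CG}. The proof applies to locally flat disks by \cite{FQ}.
\item[(ii)] We have $\sigma(K_1\#K_2,\chi_1\oplus\chi_2)=\sigma(K_1,\chi_1)+\sigma(K_2,\chi_2)$ \cite{Gilmer, Lith}.
\item[(iii)] Let $\eta$ be an unknotted curve disjoint from a Seifert surface for $K$, whose two lifts represent $\pm y\in H_1(\Sigma(K))$. Let $K'$ be the satellite obtained by tying a knot $J$ into the strands passing through $\eta$. Then $K'$ has the same Seifert form as $K$, and
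\[
\sigma(K',\chi)=\sigma(K,\chi)+2\sigma_J\big(e^{2\pi i\chi(y)}\big),
\]
where $\sigma_J$ is the Tristram--Levine signature \cite{Lith}.
\end{enumerate}

For an odd prime $p$, let $H$ be the $p$-primary subgroup of $H_1(\Sigma(K))$, and define
\[
A_p(K)=(H,(f,q)),\qquad f(x)=\sigma(K,\lk(x,\cdot)),\qquad q(x)=\lk(x,x).
\]
The pairing $D_aD_bq=2\lk(a,b)$ is non-singular on $H$, so $A_p(K)$ is an even profile. By (ii), $A_p$ takes connected sums to sums. By (i), it is null for topologically slice knots. Proposition~\ref{prop:mult} therefore gives, for each chiral prime $P$, a homomorphism
\[
m_P\circ A_p:\Ctop\to\Z.
\]

Suppose that for each $p$ in an infinite set of odd primes we have a knot $K_p$ whose determinant is a power of $p$, such that $P_p=A_p(K_p)$ is a chiral prime. Then the $K_p$ and the homomorphisms $m_{P_p}\circ A_p$ satisfy \eqref{eq:dual}, because $A_p(K)$ is trivial unless $p$ divides the determinant of $K$.

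\begin{proof}[Proof of Theorem \ref{thm:top}]
For (1), let $K_p$ be the twist knot with Alexander polynomial $kt^2-(2k+1)t+k$, where $4k+1=p^2$. It is algebraically slice, and $H_1(\Sigma(K_p))\cong\Z/p^2$. Casson and Gordon prove that $K_p$ is not slice for $p\geq5$ by exhibiting a character $\chi$ of order $p$ with $\sigma(K_p,\chi)\neq 0$ \cite{CG}. Since $f(0)=0$, the function $f$ is not constant on $pH$. For $p\equiv3\pmod4$, Lemma~\ref{lem:criteria}(2) shows that $A_p(K_p)$ is a chiral prime, and (1) follows.

For (2), let $p$ be any odd prime. Let $R$ be the connected sum of $n$ copies of $T_{2,p}\#-T_{2,p}$. This is a slice knot with $H=H_1(\Sigma(R))\cong(\Z/p)^{2n}$. Write $f_0$ for the real-valued function of $A_p(R)$.

Fix a Seifert surface for $R$. Every class in $H$ is represented by a lift of a curve in the complement of this surface. Choose such a curve $\eta_y$ for each $y\in H$. After crossing changes among these curves, performed away from the surface, we may assume that they form an unlink. Let $J$ be the connected sum of $N$ left-handed trefoils, and let $K_p$ be the result of tying $J$ along every $\eta_y$. Then $K_p$ has the same Seifert form as $R$, so it is algebraically slice.

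A non-zero character of $H$ takes each value in $(\frac1p\Z)/\Z$ exactly $p^{2n-1}$ times. Applying (iii) repeatedly, we find that the function of $A_p(K_p)$ is given by $f(0)=0$ and
\[
f(x)=f_0(x)+C\quad\text{for } x\neq 0,\qquad\text{where}\qquad C=2p^{2n-1}\sum_{j=1}^{p-1}\sigma_J\big(e^{2\pi ij/p}\big).
\]
The terms of this sum are non-negative, and the term with $j=(p-1)/2$ equals $2N$. Choose $N$ so large that $C>3\max|f_0|$.

Then $f$ attains its minimum only at $0$. By Lemma~\ref{lem:criteria}(3), $A_p(K_p)$ is reduced and not isomorphic to its negative. If it were a sum of two non-trivial profiles, there would be $x',x''\in H$, with $x'$, $x''$ and $x'+x''$ all non-zero, such that $f(x'+x'')=f(x')+f(x'')$. This would give
\[
C=f_0(x'+x'')-f_0(x')-f_0(x''),
\]
contrary to the choice of $N$. So $P_p=A_p(K_p)$ is a chiral prime.

Finally, if $K$ has unknotting number at most $n$, then $H_1(\Sigma(K))$ is generated by $n$ elements \cite{Wendt}. It therefore has no subquotient isomorphic to $(\Z/p)^{2n}$, and $m_{P_p}(A_p(K))=0$ for every $p$. Thus the summand spanned by the $K_p$ descends to the quotient.
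\end{proof}

\end{document}
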